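\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}
\numberwithin{corollary}{section}
\numberwithin{remark}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Unbounded Stokes flows in three-dimensional domains and the Xie-Heywood conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the Stokes flow in an arbitrary 3D domain, driven by a smooth force and at rest on the boundary, has to be bounded. The energy relation places the velocity in $L^6$. We construct a bounded domain, smooth except at one point, in which the velocity belongs to no $L^r$ with $r>6$, and neither does one of the Stokes eigenfunctions. This disproves the inequality conjectured by Xie and Heywood. We also show that the Wiener test does not guarantee boundedness for the Stokes system, nor for the Lam\'e system of a nearly incompressible material, and we find all pairs $(q,r)$ for which the $L^q$-$L^r$ estimate of the Stokes semigroup holds independently of the domain. The proof applies a monolithic formulation, energy estimates and duality to a hollow rigid body which amplifies the velocity of the surrounding flow.
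\end{abstract}

\section{Introduction}
\label{intro}

We are concerned with the size of the weak solution to
\begin{equation}
-\Delta u+\nabla p=f,\quad \dv u=0\quad\mbox{in $\Omega$},\qquad u|_{\partial\Omega}=0,
\label{stokes}
\end{equation}
when nothing is assumed about the boundary of $\Omega\subset\R^3$. For the Laplacian the maximum principle makes the boundary irrelevant. Indeed, Xie \cite{X91} proved that $\sup|u|^2\leq\frac{1}{2\pi}\|\nabla u\|_2\|\Delta u\|_2$ for functions vanishing on the boundary of an arbitrary open set. The corresponding inequality for the Stokes operator $A$,
\begin{equation}
\sup_\Omega|u|^2\leq C\|\nabla u\|_2\|Au\|_2,\qquad u\in D(A),
\label{xie}
\end{equation}
with $C=1/(3\pi)$ for every open set, was conjectured by Xie \cite{X92} and pursued by Heywood \cite{He01,He16} as the basis of a Navier-Stokes theory free of any assumption on the boundary. Behind \eqref{xie} lies a more primitive question: is the solution to \eqref{stokes} bounded when $\Omega$ is bounded and $f\in C_0^\infty(\Omega)$? One may ask the same for the Lam\'e system
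\begin{equation}
-\Delta u-\gamma\nabla\dv u=f\quad\mbox{in $\Omega$},\qquad u|_{\partial\Omega}=0,
\label{lame}
\end{equation}
and ask further whether the classical Wiener test decides continuity at a boundary point. Questions of this kind for elliptic systems are among those collected by Maz'ya \cite{Ma}. The purpose of the present paper is to answer them in the negative, for \eqref{stokes} and for \eqref{lame} with large $\gamma$.

Let us recall the literature, which points in the opposite direction. In bounded Lipschitz domains, the maximum modulus estimate is due to Dahlberg and Kenig \cite{DK} for \eqref{lame} and to Shen \cite{Sh} for \eqref{stokes}. Brown and Shen \cite{BS} proved \eqref{xie} in such domains, with a constant depending on the domain. Kozlov, Maz'ya and Schwab \cite{KMS} showed that the vertex of a cone produces no unbounded Stokes flow of finite energy. In arbitrary domains, Luo and Maz'ya \cite{LM} established the sufficiency of the Wiener test for \eqref{lame} when $\gamma$ lies in a bounded interval around zero, and Mayboroda and Maz'ya \cite{MM} proved the boundedness of the gradient for the biharmonic equation. For the Stokes operator in an arbitrary open set one has the estimates coming from the energy, which stop at $L^6$; see Borchers and Miyakawa \cite{BM}, Sohr \cite{So} and Monniaux \cite{Mo} for their use in the nonlinear problem. To the best of our knowledge, it was not known whether any exponent beyond $6$ can be reached. We prove that none can.

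Our method resembles that of Hishida's study \cite{Hi} of the fluid-rigid ball interaction. There, following Silvestre \cite{Sil} and Takahashi and Tucsnak \cite{TT}, the velocities of the fluid and of the body form a single solenoidal field. A flow known in the whole space is cut off near the body, the remainder is controlled by the energy relation, and whatever the energy does not see is recovered by testing against the adjoint solution. In \cite{Hi} this scheme yields upper bounds. We use a similar, stationary scheme to obtain a lower bound. It suits this purpose because the monolithic field and its energy estimates do not depend on the shape of the body, so that the shape may be made extremely complicated. The quantity recovered by duality is the flux through a hole in the body, and the adjoint solution is the flow driven by a pump placed in that hole.

The new ingredient is the body itself, and we describe heuristically how it works. On an obstacle of size $\rho$ in a flow of unit speed, the pressure is of order $1/\rho$. If the obstacle is hollow and has an opening, this pressure drives a flux of order $\rho^2$. Let us take $N$ such obstacles as the leaves of a hollow tree, and let all the flux pass through one hole of radius $\ell$ at the root. That hole offers no more resistance than the leaves if $\ell=N^{1/3}\rho$, and then the speed in it is $N\rho^2/\ell^2=N^{1/3}$. The difficulty is that the tree shields its own leaves. However, slender branches have small capacity, and $N$ can be almost as large as $1/\rho$ before the shielding matters. The speed at the root is then almost $\ell^{-1/2}$, the largest value compatible with the energy. To make this rigorous we hide the pipes behind a flat plate. The flow past a flat plate is expressed by a single harmonic function, a classical fact found in Roscoe \cite{Ro}, and this gives a sign to the pressure at every leaf.

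The rest of the paper is arranged as follows. Section \ref{result} contains the notation and the main results. In section \ref{mono} we set up the monolithic formulation and state the key estimate, Proposition \ref{key}. Its proof occupies section \ref{body}. The theorems are deduced in section \ref{proofs}.

\section{Main results}
\label{result}

\subsection{Stokes operator in an arbitrary domain}

By $B_s(y)$ we denote the open ball with center $y$ and radius $s$, and $B_s=B_s(0)$. We write $x=(x',x_3)$, $e=(0,0,1)$ and $\Sigma=\{x_3=0\}$. For $y\in\Sigma$ we put $B_s^\pm(y)=B_s(y)\cap\{\pm x_3>0\}$. The norm of $L^r(G)$ is $\|\cdot\|_{r,G}$, where $G$ is omitted if it is the whole domain of the function, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing.

For an open set $G\subset\R^3$, let $C^\infty_{0,\sigma}(G)$ be the class of smooth solenoidal fields with compact support in $G$. Its completion with respect to $\|\nabla\cdot\|_2$ is the Hilbert space $V(G)$, whose elements are extended by zero, so that $V(G)\subset L^6(\R^3)$. Its closure in $L^2$ is $L^2_\sigma(G)$, and $\mathbb P$ is the orthogonal projection onto this space. The Stokes operator $A$ is the self-adjoint operator in $L^2_\sigma(G)$ associated with the form $\langle\nabla u,\nabla\varphi\rangle$ on the $W^{1,2}$-closure of $C^\infty_{0,\sigma}(G)$. In a bounded domain, the weak solution to \eqref{stokes} is $A^{-1}\mathbb Pf$, and the one to \eqref{lame} is taken from $W^{1,2}_0$. We regard \eqref{stokes} as the case $\gamma=\infty$ of \eqref{lame}.

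A {\it body} is the closure of a bounded open set with $C^\infty$ boundary whose complement is connected. We say that a domain $\Omega$ is of {\it class $\mathcal S$}, with singular point $x_*$, if
\[
\Omega=B_1\setminus\Big(\{x_*\}\cup\bigcup_jK^j\Big),
\]
where $K^j\subset B_{1/4}\setminus\{x_*\}$ are disjoint bodies converging to $x_*$, and if $\Omega$ contains the shell $\{s\leq|x-x_*|\leq2s\}$ for a sequence $s\to0$. Then $\partial\Omega$ is smooth away from $x_*$.

\subsection{Main results}

\begin{theorem}
There exist a domain $\Omega$ of class $\mathcal S$ with singular point $0$ and a bounded linear map $\Lambda:D(A)\to\R^3$ such that every $u\in D(A)$ with $\Lambda u\neq0$ satisfies
\begin{equation}
u\notin L^r(\Omega\cap B_s)\qquad\mbox{for all $r\in(6,\infty]$ and $s>0$}.
\label{bad}
\end{equation}
Moreover, \eqref{bad} holds for each of the following fields:
\begin{enumerate}
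\item the weak solution to \eqref{stokes} with some $f\in C^\infty_{0,\sigma}(\Omega)$;
\item some eigenfunction of $A$;
\item given any $t>0$, the flow $e^{-tA}a$ with some $a\in C^\infty_{0,\sigma}(\Omega)$.
\end{enumerate}
\label{thm1}
\end{theorem}

\begin{corollary}
In the domain of Theorem \ref{thm1}, inequality \eqref{xie} is false for every $C$. Nor does it hold with one constant for all bounded domains with $C^\infty$ boundary.
\label{cor}
\end{corollary}

The second result concerns the Wiener test. Here $\operatorname{cap}$ is the Newtonian capacity.

\begin{theorem}
There is $\gamma_0<\infty$ with the following property. For every $\gamma\in[\gamma_0,\infty]$ there exist a domain $\Omega$ of class $\mathcal S$ and $f\in C^\infty_{0,\sigma}(\Omega)$ such that
\begin{equation}
\int_0^1\operatorname{cap}\big(B_s(x_*)\setminus\Omega\big)\,\frac{ds}{s^2}=\infty,
\label{wiener}
\end{equation}
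while the weak solution to \eqref{lame} is unbounded in every neighborhood of $x_*$.
\label{thm2}
\end{theorem}

Thus every boundary point of this domain is regular for the Laplacian. Our last result identifies the $L^q$-$L^r$ estimates which are independent of the domain.

\begin{theorem}
Let $1\leq q\leq r\leq\infty$. The estimate
\begin{equation}
\|e^{-tA}\mathbb Pf\|_r\leq Ct^{-(3/q-3/r)/2}\|f\|_q,\qquad t>0,\quad f\in L^q(\Omega)\cap L^2(\Omega),
\label{LqLr}
\end{equation}
holds with one constant for all domains $\Omega\subset\R^3$ if and only if
\[
6/5\leq q\leq2\leq r\leq6.
\]
\label{thm3}
\end{theorem}

\begin{remark}
The exponent in \eqref{bad} is optimal, since $D(A)\subset L^6$ in every open set. The sufficiency in Theorem \ref{thm3} is the well-known consequence of this fact; the new assertion is the necessity.
\end{remark}

\begin{remark}
In a domain of class $\mathcal S$, the space $V(\Omega)$ consists of all solenoidal fields in $W^{1,2}_0(\Omega)$, see Lemma \ref{density}. Hence the two usual definitions of weak solution agree.
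\end{remark}

\begin{remark}
We do not compute $\gamma_0$, and we do not know what happens between the range of \cite{LM} and $\gamma_0$.
\end{remark}

\section{Monolithic formulation}
\label{mono}

\subsection{Preliminaries}

We use the following standard facts, for which we refer to Galdi \cite[Chapters III and IV]{Ga}.

(F1) Let $G$ be a half ball or a spherical shell. The Bogovskii operator $\mathbb B$ assigns to each $g\in L^2(G)$ with mean zero a field $\mathbb Bg\in W^{1,2}_0(G)$ with $\dv\mathbb Bg=g$ and $\|\nabla\mathbb Bg\|_2\leq C\|g\|_2$. The constant is invariant under translation and dilation of $G$, and $\mathbb Bg\in C_0^\infty(G)$ if $g\in C_0^\infty(G)$. By duality, the mean-free pressure $\pi$ of a solution $z$ to the homogeneous Stokes system in $G$ satisfies $\|\pi\|_{2,G}\leq C\|\nabla z\|_{2,G}$.

(F2) Let $G$ be a bounded or exterior open set with smooth boundary. Then $V(G)$ contains every solenoidal $\varphi\in L^6(\R^3)$ with $\nabla\varphi\in L^2(\R^3)$ which vanishes outside $G$. For arbitrary $G$, it contains those with compact support in $G$.

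(F3) Let $B$ be a ball of radius $s\leq1$ and $B'$ the concentric ball of radius $7s/8$. If $v$ solves the Stokes system in $B$ with force $g$, then
\[
[v]_B:=\|v\|_{\infty,B'}+\|\nabla v\|_{6,B'}\leq Cs^{-1}\big(\|v\|_{6,B}+\|\nabla v\|_{2,B}+\|g\|_{2,B}\big).
\]

(F4) If $\{z,\pi\}\in W^{1,2}\times L^2$ solves the homogeneous Stokes system in $B_s^+(y)$ and $z=0$ on the flat part of the boundary, then it is smooth up to that part, and
\[
\sup_{B^+_{s/2}(y)}\big(|\nabla z|+|\pi|\big)\leq Cs^{-3/2}\big(\|\nabla z\|_{2,B_s^+(y)}+\|\pi\|_{2,B_s^+(y)}\big).
\]

Fix $\chi_0\in C_0^\infty(B_{3/2})$ with $\chi_0=1$ on $B_{5/4}$. For solenoidal $v\in W^{1,2}(B_{2s})$ we define the lift
\[
\mathcal L_sv=\chi_0(\cdot/s)v-\mathbb B\big[v\cdot\nabla\big(\chi_0(\cdot/s)\big)\big],
\]
where $\mathbb B$ is taken in the shell $\{s<|x|<7s/4\}$. This field is solenoidal, equals $v$ on $B_s$ and has compact support in $B_{2s}$. We have
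\begin{equation}
\|\nabla\mathcal L_sv\|_2\leq C\big(\|\nabla v\|_{2,B_{2s}}+s^{-1}\|v\|_{2,B_{2s}}\big)
\label{lift1}
\end{equation}
and, when $v$ is defined on $\R^3$,
\begin{equation}
\|\nabla(v-\mathcal L_sv)\|_2\leq C\big(\|\nabla v\|_{2,\{|x|>s\}}+s^{-1}\|v\|_{2,\{s<|x|<2s\}}\big).
\label{lift2}
\end{equation}
The lift may of course be centered at any point.

\begin{lemma}
Let $\Omega$ be of class $\mathcal S$, and let $G\subset B_1$ be a ball which contains $x_*$ and whose boundary meets no $K^j$. If $\varphi\in W^{1,2}_0(G)$ vanishes on every $K^j$, then $\varphi\in W^{1,2}_0(G\cap\Omega)$. If it is also solenoidal, then $\varphi\in V(G\cap\Omega)$.
\label{density}
\end{lemma}

\begin{proof}
Center the lift at $x_*$ and take $s$ from the definition of the class $\mathcal S$. For solenoidal $\varphi$, the field $\varphi-\mathcal L_s\varphi$ vanishes outside the smooth open set $(G\cap\Omega)\setminus\overline{B_s(x_*)}$, and so lies in $V(G\cap\Omega)$ by (F2). By \eqref{lift1},
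\[
\|\nabla\mathcal L_s\varphi\|_2\leq C\big(\|\nabla\varphi\|_{2,B_{2s}(x_*)}+\|\varphi\|_{6,B_{2s}(x_*)}\big)\to0\qquad(s\to0).
\]
For the first assertion one omits the Bogovskii term.
\end{proof}

\subsection{Flow past a rigid body}

Let $16\leq R\leq\infty$, with $B_\infty=\R^3$, and let $K\subset B_3$ be compact. We denote by $Q_K$ the orthogonal projection in $V(B_R)$ onto the orthogonal complement of $V(B_R\setminus K)$. For a solenoidal field $v$ of class $W^{1,2}$ on $B_8$ we set
\begin{equation}
T_Kv=v-Q_K\mathcal L_4v.
\label{T}
\end{equation}
By (F2), the field $Q_K\mathcal L_4v$ does not depend on the choice of the lift, so that \eqref{T} is compatible with rotations. If $K$ is a body, then $Q_K\mathcal L_4v$ is the only element of $V(B_R)$ which equals $v$ on $K$ and is orthogonal to $V(B_R\setminus K)$. For a constant vector $v$ it is the monolithic velocity of the body translating through the fluid in the container $B_R$. In general, $T_Kv$ is the flow into which the ambient flow $v$ is changed when $K$ is held fixed in it.

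Everything in this paper rests on the following estimate.

\begin{proposition}
There are absolute constants $c_0,C_0>0$ with the following property. Given $\alpha\in(0,1/10)$, one can find arbitrarily small $\ell>0$ such that, for every $R\in[\ell^{-\alpha},\infty]$ and every unit vector $\nu$, some body $K\subset B_3$ satisfies
\begin{equation}
\|T_Kv\|_{r,B_3}\geq c_0\,\ell^{3/r-1/2}\Big(\ell^\alpha|\nu\cdot U|-C_0\|v-U\|_{W^{1,2}(B_8)}\Big)
\label{key-est}
\end{equation}
for all $r\in[1,\infty]$, $U\in\R^3$ and solenoidal $v\in W^{1,2}(B_8)$.
\label{key}
\end{proposition}

\section{Construction of the amplifying body}
\label{body}

Throughout this section we fix $\delta=\alpha/30$ and $\lambda=2^{-1/(1-\delta)}\in(1/3,1/2)$. A small number $\theta\in(0,1/4]$, depending only on $\delta$, will be fixed in Lemma \ref{lem-pressure}. The integer $n$ will be large, and we set
\begin{equation}
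\rho=\lambda^n,\qquad N=2^n=\rho^{\delta-1},\qquad\tau=\rho^{6\delta},\qquad\ell^3=\tau^4\rho^3N=\rho^{2+25\delta}.
\label{para}
\end{equation}
Note that $R\geq\ell^{-\alpha}\geq\rho^{-20\delta}\geq\tau^{-2}$. Unless stated otherwise, the constants $c,C>0$ may depend on $\delta$ and $\theta$, but never on $n$ or $R$.

\subsection{The plate}

For a word $\omega\in\{-1,1\}^k$ of length $|\omega|=k\leq n$, we define the node
\[
y_\omega=\Big(\sum_{i=1}^k\omega_i\lambda^{i-1},\ \lambda^k,\ 0\Big)\in\Sigma.
\]
The empty word gives the root $y_0=(0,1,0)$, and the nodes with $|\omega|=n$ are called leaves. For $k\geq1$, let $I_\omega$ be the segment joining $y_\omega$ to its parent, whose word is obtained by deleting the last letter. Its length lies between $\lambda^{k-1}$ and $2\lambda^{k-1}$. We put
\[
M_\omega=\{x\in\R^3;\ \dist(x,I_\omega)\leq\theta\lambda^{|\omega|}\},\qquad\Gamma=\Sigma\cap\bigcup_{1\leq|\omega|\leq n}M_\omega\subset B_3,
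\]
and call $\Gamma$ the plate.

Since $\lambda<1/2$, distinct nodes of generation $k$ are at least $2\lambda^{k-1}$ apart. Moreover,
\begin{equation}
M_\omega\subset\{3\lambda^k/4\leq x_2\leq9\lambda^{k-1}/8\}\qquad(k=|\omega|).
\label{strip}
\end{equation}
Hence the sets $M_\omega$ have bounded overlap, and two of them can meet only if their generations differ by at most one.

\begin{lemma}
There is a constant $C_1$, depending only on $\delta$, such that the total length of all segments is at most $C_1$ and that, for every leaf $y$ and $s\geq\rho$, the total length of those $I_\omega$ for which $M_\omega$ meets $\overline{B_s(y)}$ is at most $C_1s$.
\label{length}
\end{lemma}

\begin{proof}
The first assertion follows from $2\lambda<1$. For the second, let $j\geq0$ be the smallest integer with $\lambda^j\leq3s$. The ball lies in $\{x_2\leq2s\}$, so that by \eqref{strip} only generations $k\geq j$ can occur. Each such $M_\omega$ lies within distance $C\lambda^j$ of the node of generation $j$ from which it descends. If $j\geq1$, then $s<\lambda^j$, and only a bounded number of these nodes are involved. If $j=0$, there is just one. Thus the length is at most $C\sum_{k\geq j}2^{k-j}\lambda^k\leq Cs/(1-2\lambda)$, with absolute constants $C$.
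\end{proof}

\subsection{Flow past the plate}

Let $1-\Phi$ be the capacitary potential of $\Gamma$. Since $\Gamma$ is a union of discs, $\Phi$ is continuous. It is harmonic off $\Gamma$, subharmonic in $\R^3$ and even in $x_3$. It satisfies $0\leq\Phi\leq1$, $\Phi|_\Gamma=0$ and $\nabla\Phi\in L^2(\R^3)$. Following \cite{Ro}, we set
\begin{equation}
u_0=\Phi e-x_3\nabla\Phi,\qquad p_0=-2\partial_3\Phi.
\label{explicit}
\end{equation}
A direct computation gives $\dv u_0=0$ and $\Delta u_0=\nabla p_0$ off $\Gamma$. For every $h$ harmonic off $\Sigma$, interior estimates yield
\begin{equation}
\|x_3\nabla^2h\|_{2,\R^3\setminus\Sigma}\leq C\|\nabla h\|_2.
\label{harm}
\end{equation}
Thus $x_3\nabla\Phi$ has square integrable gradient and zero trace on $\Sigma$. It follows that $u_0$ is solenoidal in $\R^3$, that $\nabla u_0\in L^2(\R^3)$, and that $u_0=0$ on $\Gamma$. At interior points of $\Gamma$ we have $\nabla\Phi=(\partial_3\Phi)e$. Hence the traction on the upper face is purely normal:
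\begin{equation}
\partial_3u_0-p_0e=2(\partial_3\Phi)e\qquad\mbox{at $x_3=0+$}.
\label{traction0}
\end{equation}
By odd reflection we have, on each side of $\Sigma$,
\begin{equation}
|\nabla^j\Phi(x)|\leq C\lambda^{-jk}\quad(j\leq3)\qquad\mbox{if $\dist(x,I_\omega)\leq\theta\lambda^k/2$, $k=|\omega|$}.
\label{upper}
\end{equation}
The next lemma, proved by an iteration of Wiener type, shows that \eqref{upper} with $j=1$ is almost sharp at every leaf.

\begin{lemma}
If $\theta$ is small enough, depending only on $\delta$, then at every leaf $y$ the derivative from above satisfies
\[
c\rho^{\delta-1}\leq\partial_3\Phi(y)\leq C\rho^{-1}.
\]
\label{lem-pressure}
\end{lemma}

\begin{proof}
For $x\in M_\omega$ with $k=|\omega|$ we have
\[
\int_{I_\omega}\frac{d\xi}{|x-\xi|}\geq\int_0^{\lambda^k}\frac{dt}{t+\theta\lambda^k}\geq\log\frac1\theta.
\]
Set $\varepsilon=C_1/\log(1/\theta)$. By Lemma \ref{length}, for each $s\geq\rho$ there is a positive measure of mass at most $\varepsilon s$ whose potential $\Theta_s$, with kernel $1/|x|$, is at least $1$ on $\Gamma\cap\overline{B_s(y)}$. Likewise, $1-\Phi$ is dominated by the potential of a mass at most $\varepsilon$. Recall that the mean of such a potential over a sphere does not exceed the mass divided by the radius.

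Let $m(s)$ be the mean of $\Phi$ over $\partial B_s(y)$. Then $m(1)\geq1-\varepsilon$. Since $\Phi$ is subharmonic, the Poisson formula gives $\Phi\leq6m(2s)$ on $\overline{B_s(y)}$. Let $h$ be harmonic in $B_s(y)$ with boundary values $\Phi$. The maximum principle in $B_s(y)\setminus\Gamma$ shows that $h-\Phi\leq6m(2s)\Theta_s$ in $B_s(y)$. Taking the mean over $\partial B_{s/2}(y)$, we find
\begin{equation}
m(s)-m(s/2)\leq12\varepsilon\,m(2s)\qquad(s\geq\rho).
\label{iteration}
\end{equation}
We now fix $\theta$ so that $1-24\varepsilon\geq2^{-\delta}$. If $m(2s)\leq2m(s)$, then \eqref{iteration} gives $m(s/2)\geq2^{-\delta}m(s)\geq m(s)/2$. The hypothesis holds for $s=1$. By induction, the number $s=2^{-i}\in[\rho,2\rho)$ satisfies
\[
m(s)\geq s^\delta/2,\qquad\Phi\leq6m(2s)\leq12m(s)\quad\mbox{on $\partial B_s(y)$}.
\]

The band $\{|x_3|<s/24\}$ occupies the fraction $1/24$ of this sphere. Hence the mean of $|x_3|\Phi$ over the sphere is at least $s\,m(s)/48$. Let $\widetilde h$ be harmonic in $B_s(y)$ with boundary values $\Phi\operatorname{sgn}x_3$. Then $\Phi\geq\widetilde h$ in $B_s^+(y)$, and both functions vanish at $y$. Since $\partial_3\widetilde h(y)$ is $3s^{-2}$ times the mean of $|x_3|\Phi$, we obtain $\partial_3\Phi(y)\geq m(s)/(16s)$. This is the lower bound, and the upper bound is contained in \eqref{upper}.
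\end{proof}

\subsection{Solid pipes behind the plate}

We define the radii
\begin{equation}
a_k=\big(\ell^3\lambda^k2^{-k}\big)^{1/4}=\tau\lambda^k(2\lambda^3)^{(n-k)/4}\leq\tau\lambda^k\qquad(1\leq k\leq n).
\label{radii}
\end{equation}
In particular $a_n=\tau\rho$. We take $n$ so large that $4\tau\leq\theta$ and $\ell\leq a_1$, and we set
\[
H=\bigcup_{1\leq|\omega|\leq n}\{x;\ x_3<0,\ \dist(x,I_\omega)<a_{|\omega|}\},\qquad S=\Gamma\cup\overline H\subset B_3.
\]
For the moment the pipes $H$ are solid. We compare $u_0$ with the flow $u_1=T_Se$ past $S$.

\begin{lemma}
We have $\|\nabla(u_1-u_0)\|_{2,B_R}\leq C\tau$.
\label{solid}
\end{lemma}

\begin{proof}
It is enough to find a solenoidal field $\widehat u$ which vanishes near $S$, equals $e$ outside a compact subset of $B_R$, and satisfies
\begin{equation}
\|\nabla(\widehat u-u_0)\|_2\leq C\tau.
\label{competitor}
\end{equation}
Indeed, $u_1-\widehat u$ then belongs to $V(B_R\setminus S)$. Both $u_1$ and $u_0$ are orthogonal to this space in the Dirichlet product, whence $\|\nabla(u_1-\widehat u)\|_{2,B_R}\leq\|\nabla(u_0-\widehat u)\|_2$.

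Let $\Gamma^\sigma$ be the closed $\sigma$-neighborhood of $\Gamma$ in $\Sigma$, and let $\Phi^\sigma$ and $u^\sigma$ be defined as $\Phi$ and $u_0$ with $\Gamma^\sigma$ in place of $\Gamma$. As $\sigma\to0$ we have
\[
\|\nabla(\Phi^\sigma-\Phi)\|_2^2=C(\operatorname{cap}\Gamma^\sigma-\operatorname{cap}\Gamma)\to0.
\]
By \eqref{harm} we can fix $\sigma$ so that $\|\nabla(u^\sigma-u_0)\|_2\leq\tau$. The bounds \eqref{upper} hold for $\Phi^\sigma$ as well. For $x'$ in the interior of $\Gamma^\sigma$ we put
\[
W(x)=\int_0^{x_3}\big(u_2^\sigma,-u_1^\sigma,0\big)(x',t)\,dt.
\]
Since $u^\sigma$ is solenoidal and vanishes on $\Gamma^\sigma$, we have $\rot W=u^\sigma$. Moreover, $W$ is locally of class $W^{2,\infty}$ and $W=O(x_3^2)$. By \eqref{upper},
\begin{equation}
|\nabla^jW|\leq Ca_k^{2-j}\lambda^{-k}\quad(j=0,1,2)\qquad\mbox{if $\dist(x,I_\omega)\leq2a_k$, $k=|\omega|$}.
\label{W}
\end{equation}

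Let $\zeta$ be a smooth function with $\zeta=1$ on $[0,3/2]$ and $\zeta=0$ on $[2,\infty)$, and set
\[
\chi=1-\prod_\omega\Big(1-\zeta\big(\dist(x,I_\omega)/a_{|\omega|}\big)\Big).
\]
Then $\chi=1$ near $\overline H$. By the overlap properties of $M_\omega$, and because $a_{k+1}/a_k$ is constant, we have $|\nabla^j\chi|\leq Ca_k^{-j}$ for $j\leq2$ on the set in \eqref{W}. That set has measure at most $Ca_k^2\lambda^k$. Therefore
\[
\|\nabla\rot(\chi W)\|_2^2\leq C\sum_{k=1}^n2^k\lambda^{-2k}a_k^2\lambda^k\leq C\tau^2\sum_{k=1}^n(2\lambda)^k\leq C\tau^2.
\]
Next let $\chi_1=\zeta_1(x')\zeta(|x_3|/d)$, where $\zeta_1$ is smooth, equals $1$ near $\Gamma$ and is supported in the interior of $\Gamma^\sigma$. As $d\to0$, the field $\nabla\rot((1-\chi)\chi_1W)$ stays bounded and its support has measure $O(d)$. So its $L^2$ norm is at most $\tau$ for small $d$. The field
\[
\widetilde u=u^\sigma-\rot\big((\chi+(1-\chi)\chi_1)W\big)
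\]
is then solenoidal, vanishes near $S$ and satisfies \eqref{competitor}.

Finally, for $|x|\geq4$ we have $|\widetilde u-e|\leq C|x|^{-1}$ and $|\nabla\widetilde u|\leq C|x|^{-2}$. We take $\widehat u=e+\mathcal L_s(\widetilde u-e)$ with $s=\tau^{-2}/2\leq R/2$. By \eqref{lift2}, this adds an error of at most $Cs^{-1/2}\leq C\tau$.
\end{proof}

Let $\pi$ be the mean-free pressure of $z=u_1-u_0$ in $B_4^+$. We choose a pressure $p_1$ of $u_1$ in $B_R\setminus S$ which equals $p_0+\pi$ in $B_4^+$, and we denote by
\[
t_1=\partial_3u_1-p_1e
\]
the traction on the upper face of the plate. We also introduce the open discs
\[
O_0=\Sigma\cap B_\ell(y_0),\qquad O_\omega=\Sigma\cap B_{a_n}(y_\omega)\quad(|\omega|=n).
\]

\begin{lemma}
There exist a number $P\geq c\rho^{\delta-1}$ and a set $\mathcal I$ of $N'\geq c\tau N$ words of length $n$ such that
\begin{equation}
|t_1-Pe|\leq C\tau\rho^{-1-\delta/2}\quad\mbox{on $O_\omega$ for $\omega\in\mathcal I$},\qquad|t_1|\leq C\quad\mbox{on $O_0$}.
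\label{traction}
\end{equation}
\label{select}
\end{lemma}

\begin{proof}
By (F1) and Lemma \ref{solid}, we have $\|\nabla z\|_{2,B_4^+}+\|\pi\|_{2,B_4^+}\leq C\tau$. Also, $z=0$ on $\Gamma$. Applying (F4) in $B^+_{\theta\lambda}(y_0)$ and using \eqref{traction0} and \eqref{upper}, we get the bound on $O_0$. Applying (F4) in the disjoint half balls $B^+_{\theta\rho}(y_\omega)$, we get
\[
\sum_{|\omega|=n}\sup_{O_\omega}\big(|\nabla z|+|\pi|\big)^2\leq C\rho^{-3}\tau^2.
\]
Hence for at least half of the leaves the supremum of $|\nabla z|+|\pi|$ is at most $C\tau\rho^{-3/2}N^{-1/2}=C\tau\rho^{-1-\delta/2}$. By \eqref{upper}, the oscillation of $\partial_3\Phi$ on $O_\omega$ is at most $C\tau/\rho$. By Lemma \ref{lem-pressure}, the values $2\partial_3\Phi(y_\omega)$ lie in $[c\rho^{\delta-1},C\rho^{-1}]$, which is covered by $C/\tau$ intervals of length $\tau/\rho$. One of these intervals contains the values at $c\tau N$ or more of the leaves just found. Let $\mathcal I$ consist of these, and let $P$ be one of their values. Then \eqref{traction} follows from \eqref{traction0}.
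\end{proof}

\subsection{The hollow body and its conductance}

We now hollow out the pipes, and open holes at the root and at the selected leaves:
\[
O=O_0\cup\bigcup_{\omega\in\mathcal I}O_\omega,\qquad K_0=(\Gamma\cup\partial H)\setminus O.
\]
The set $K_0$ is a compact subset of $S$. The lower half ball under each hole is contained in $H$. Each hole is surrounded by a flat ring of twice its radius which belongs to $K_0$. We put $X=V(B_R\setminus K_0)$ and introduce the flux through the root,
\[
\eta(\varphi)=\int_{O_0}\varphi_3\,dx'.
\]
The trace inequality $\|\varphi\|_{4,\Sigma}\leq C\|\nabla\varphi\|_2$ shows that, with an absolute constant,
\begin{equation}
|\eta(\varphi)|\leq C\ell^{3/2}\|\nabla\varphi\|_2\qquad\mbox{for $\varphi\in V(\R^3)$}.
\label{trace}
\end{equation}
Let $\Psi\in X$ be the solution to the adjoint problem
\begin{equation}
\langle\nabla\varphi,\nabla\Psi\rangle=\eta(\varphi)\qquad\mbox{for all $\varphi\in X$},
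\label{adjoint}
\end{equation}
and set $\kappa=\|\nabla\Psi\|_2$. Thus $\kappa$ is the norm of $\eta$ on $X$, and $\eta(\Psi)=\kappa^2$.

\begin{lemma}
We have $\kappa\geq cn^{-1}(N'/N)^{1/2}\ell^{3/2}$.
\label{conductance}
\end{lemma}

\begin{proof}
We construct $\psi\in C^\infty_{0,\sigma}(B_R\setminus K_0)$ with $|\eta(\psi)|=1$ and
\begin{equation}
\|\nabla\psi\|_2\leq Cn(N/N')^{1/2}\ell^{-3/2}.
\label{carrier}
\end{equation}
Fix $\mu\in C_0^\infty(B_{1/4})$ with integral one. For $y\in\Sigma$, let
\[
\mu^\pm_{y,s}(x)=s^{-3}\mu\big((x-y\mp se/2)/s\big),
\]
which is supported in $B_s^\pm(y)$. We say that a field $J$ carries $\mu_1$ to $\mu_2$ if $\dv J=\mu_1-\mu_2$. We use two such fields.

(a) If $\mu_1$ is one of these bumps, of size $s$, and $\mu_2=\mu_1(\cdot-b)$ with $|b|\geq s$, then $J=b\int_0^1\mu_1(\cdot-tb)\,dt$ carries $\mu_1$ to $\mu_2$. It is supported in the convex hull of their supports, and $|\nabla J|\leq Cs^{-3}$. Hence $\|\nabla J\|_2^2\leq C|b|s^{-4}$.

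(b) By (F1), a field compactly supported in $B^-_{\max\{s,s'\}}(y)$ carries $\mu^-_{y,s}$ to $\mu^-_{y,s'}$, with $\|\nabla J\|_2^2\leq C(s^{-3}+s'^{-3})$.

Put $a_0=\ell$. Let $|\omega|=k\geq1$ and let $y$ be the parent of $y_\omega$. Using first (b) and then (a), we carry $\mu^-_{y,a_{k-1}}$ to $\mu^-_{y_\omega,a_k}$ by a field $J_\omega\in C_0^\infty(H)$. By \eqref{radii},
\[
\|\nabla J_\omega\|_2^2\leq C\big(a_{k-1}^{-3}+\lambda^ka_k^{-4}\big)\leq C2^k\ell^{-3}.
\]
Let $q_\omega$ be the proportion of words in $\mathcal I$ which begin with $\omega$. In each generation we have $\sum q_\omega=1$ and $q_\omega\leq2^{n-k}/N'$, and the supports of the $J_\omega$ have bounded overlap. Thus
\[
\Big\|\nabla\sum_{|\omega|=k}q_\omega J_\omega\Big\|_2^2\leq C2^k\ell^{-3}\sum_{|\omega|=k}q_\omega^2\leq C\frac{N}{N'}\ell^{-3}.
\]
The sum of these fields over $k=1,\dots,n$ carries $\mu^-_{y_0,\ell}$ to $N'^{-1}\sum_{\mathcal I}\mu^-_{y_\omega,a_n}$, and obeys \eqref{carrier}.

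It remains to close the circuit. By (a) we carry the last density up through the holes $O_\omega$ to $N'^{-1}\sum_{\mathcal I}\mu^+_{y_\omega,a_n}$. By (F1) in $B_4^+$ we carry this to $\mu^+_{y_0,\ell}$. By (a) again we carry that down through $O_0$ to $\mu^-_{y_0,\ell}$. The Dirichlet integrals of these three fields are at most
\[
C\big((N'a_n^3)^{-1}+\ell^{-3}\big)\leq C\frac N{N'}\ell^{-3},
\]
because $Na_n^3=\ell^3/\tau$. The sum $\psi$ of all the fields above is solenoidal and supported away from $K_0$, and it satisfies \eqref{carrier}. Only the last field crosses $O_0$, so that $\eta(\psi)=-1$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Step 1. We show that the flow $u_2=T_{K_0}e$ past the hollow set satisfies
\begin{equation}
|\eta(u_2)|\geq2\ell^{3/2+\alpha}
\label{flux}
\end{equation}
for large $n$. The difference $u_2-u_1$ belongs to $X$, and $u_2$ is orthogonal to $X$. Let $\varphi\in C^\infty_{0,\sigma}(B_R\setminus K_0)$. Its support meets $\partial S$ only in $O$. Since $u_1$ vanishes on $S$ and solves the Stokes system outside, integration by parts gives
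\begin{equation}
\langle\nabla(u_2-u_1),\nabla\varphi\rangle=-\langle\nabla u_1,\nabla\varphi\rangle=\int_Ot_1\cdot\varphi\,dx'.
\label{weak}
\end{equation}
By the divergence theorem in $H$, the total flux of $\varphi$ through $O$ is zero. Hence the right-hand side of \eqref{weak} equals $-P\eta(\varphi)+\mathcal E(\varphi)$, where
\[
\mathcal E(\varphi)=\sum_{\omega\in\mathcal I}\int_{O_\omega}(t_1-Pe)\cdot\varphi\,dx'+\int_{O_0}t_1\cdot\varphi\,dx'.
\]
Since $\varphi$ vanishes on the ring around $O_\omega$, the trace and Poincar\'e inequalities give
\[
\int_{O_\omega}|\varphi|\,dx'\leq Ca_n^{3/2}\|\nabla\varphi\|_{2,B^+_{2a_n}(y_\omega)},
\]
and the same holds at the root with $\ell$ in place of $a_n$. We use \eqref{traction}, the identity $N'a_n^3=(N'/N)\ell^3/\tau$, Lemma \ref{conductance} and $N'/N\geq c\tau$ to find
\begin{equation*}
\begin{split}
|\mathcal E(\varphi)|&\leq C\Big(\tau\rho^{-1-\delta/2}(N'a_n^3)^{1/2}+\ell^{3/2}\Big)\|\nabla\varphi\|_2\\
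&\leq Cn\Big(\tau^{1/2}\rho^{-1-\delta/2}+\tau^{-1/2}\Big)\kappa\|\nabla\varphi\|_2\\
&=Cn\Big(\rho^{5\delta/2-1}+\rho^{-3\delta}\Big)\kappa\|\nabla\varphi\|_2.
\end{split}
\end{equation*}
Since $P\geq c\rho^{\delta-1}$ and $\rho=\lambda^n$, the last expression is at most $\frac12P\kappa\|\nabla\varphi\|_2$ for large $n$.

By density we may take $\varphi=\Psi$. As $u_1$ vanishes on $\Gamma\supset O_0$, we have $\eta(u_1)=0$. Then \eqref{adjoint} yields
\[
\eta(u_2)=\langle\nabla(u_2-u_1),\nabla\Psi\rangle=-P\kappa^2+\mathcal E(\Psi).
\]
Consequently, by \eqref{para},
\[
|\eta(u_2)|\geq\frac12P\kappa^2\geq cn^{-2}\rho^{7\delta-1}\ell^3=cn^{-2}\rho^{39\delta/2}\ell^{3/2}\geq2\rho^{20\delta}\ell^{3/2}
\]
for large $n$. Since $\rho\geq\ell^{3/2}$, this proves \eqref{flux}.

Step 2. We replace $K_0$ by a body. Take a decreasing sequence of compact sets $K_m\subset B_3$ with smooth boundary, containing $K_0$ in their interior, whose intersection is $K_0$. The spaces $V(B_R\setminus K_m)$ increase and their union is dense in $X$. Hence $Q_{K_m}\to Q_{K_0}$ strongly, and $|\eta(T_{K_m}e)|\geq\ell^{3/2+\alpha}$ for some $m$. Let $K$ be the body obtained by adding to $K_m$ the bounded components of its complement. The field $\mathcal L_4e$ is constant on these components, and so it is orthogonal to all fields supported in them. Therefore $T_Ke=T_{K_m}e$.

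Step 3. There is a vector $F$ such that $\eta(T_KU)=F\cdot U$ for all $U\in\R^3$. By Step 2, $|F|\geq\ell^{3/2+\alpha}$. After rotating the whole configuration about the origin, we may assume that $F$ has the direction $\nu$. On $B_4$ we have $T_K(v-U)=(1-Q_K)\mathcal L_4(v-U)$. So \eqref{trace} and \eqref{lift1} give
\begin{equation}
|\eta(T_Kv)|\geq\ell^{3/2}\Big(\ell^\alpha|\nu\cdot U|-C_0\|v-U\|_{W^{1,2}(B_8)}\Big).
\label{flux2}
\end{equation}
The field $T_Kv$ is solenoidal and vanishes on the ring around $O_0$. Hence its flux through each hemisphere with center $y_0$ and radius in $(\ell,2\ell)$, on the upper side of the plate, equals $\eta(T_Kv)$. Integrating over the radius, we get
\[
\ell\,|\eta(T_Kv)|\leq\|T_Kv\|_{1,B_{2\ell}(y_0)}\leq C\ell^{3-3/r}\|T_Kv\|_{r,B_3}.
\]
The constants in this step are absolute. Together with \eqref{flux2}, this proves \eqref{key-est}. Since $\ell\to0$ as $n\to\infty$, the proposition follows. \qed

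\section{Unbounded solutions}
\label{proofs}

\subsection{Proof of Theorem \ref{thm1} and Corollary \ref{cor}}

Step 1. We define the domain. Let $J\geq11$ be an integer to be fixed later. For $j\geq J$ we set
\[
r_j=4^{-j},\qquad x_j=(r_j,0,0),\qquad B^j=B_{r_j/2}(x_j).
\]
The balls $B^j$ are disjoint. Let $\nu_j$ run periodically through the three coordinate vectors. We apply Proposition \ref{key} with $\alpha=1/j$ and choose $\ell=\ell_j$ so small that
\[
\varepsilon_j:=\ell_j^{4/j}\leq r_j^{10}.
\]
Then $R_j:=r_j/(2\varepsilon_j)\geq\varepsilon_j^{-1/4}=\ell_j^{-1/j}$. Let $K_j$ be the body provided for $R=R_j$ and $\nu=\nu_j$, and put $K^j=x_j+\varepsilon_jK_j\subset B^j$. The domain $\Omega=B_1\setminus(\{0\}\cup\bigcup_jK^j)$ is connected and contains the shells $\{r_j/3\leq|x|\leq2r_j/3\}$. So it is of class $\mathcal S$.

Step 2. We define $\Lambda$. In this step the constants are absolute. Let $u\in D(A)$, $g=Au$ and $M=\|g\|_2$, so that $\|\nabla u\|_2\leq CM$. For a ball $B\subset B_1$, let $u^B$ be the solution to the Stokes system in the whole of $B$, with force $g$ and with $u^B-u\in V(B)$. Then $\|u^B\|_{6,B}+\|\nabla u^B\|_{2,B}\leq CM$.

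Put $G_{J-1}=B_1$ and $G_j=B_{2r_j}$ for $j\geq J$. Write $v_j=u^{G_j}$ and $r_{J-1}=4r_J$. By (F3), $[v_j]_{G_j}\leq Cr_j^{-1}M$. The difference $v_j-u\in V(G_j)$ is orthogonal to $V(G_j\cap\Omega)$. Let $z_j$ be the sum of the lifts $\mathcal L_{4\varepsilon_i}v_j$ centered at $x_i$, over $i\geq\max\{j,J\}$. These have disjoint supports, and $v_j-u-z_j\in V(G_j\cap\Omega)$ by Lemma \ref{density}. Hence \eqref{lift1} gives
\begin{equation}
\|\nabla(v_j-u)\|_{2,G_j}\leq\|\nabla z_j\|_2\leq C\Big(\sum_{i\geq\max\{j,J\}}\varepsilon_i\Big)^{1/2}[v_j]_{G_j}\leq Cr_j^4M.
\label{fill}
\end{equation}

Let $B$ be either $G_{j+1}$ or, when $j\geq J$, the ball $B^j$. It has radius $r_j/2$, and $B'\subset G_j'$ in the notation of (F3). The field $u^B-v_j$ solves the homogeneous Stokes system in $B$, and $u^B-u$ is the orthogonal projection of $v_j-u$ onto $V(B)$. By \eqref{fill}, the Sobolev inequality and (F3), we obtain
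\[
[u^B-v_j]_B\leq Cr_j^3M.
\]
Summing over $j$, we see that $[v_j]_{G_j}+[u^{B^j}]_{B^j}\leq CM$ uniformly in $j$. We also see that the limit $\Lambda u=\lim_jv_j(0)$ exists, with
\begin{equation}
|\Lambda u|\leq CM,\qquad|\Lambda u-u^{B_1}(0)|\leq Cr_J^3M.
\label{Lambda}
\end{equation}
Moreover, the Morrey inequality gives $|v_j(x_j)-v_j(0)|\leq Cr_j^{1/2}M$. Thus $U_j:=u^{B^j}(x_j)$ tends to $\Lambda u$.

Step 3. We prove \eqref{bad}. For $y\in B_{R_j}$ set
\[
\widetilde u(y)=u(x_j+\varepsilon_jy),\qquad\widetilde v(y)=u^{B^j}(x_j+\varepsilon_jy).
\]
The field $\widetilde v-\widetilde u$ belongs to $V(B_{R_j})$, equals $\widetilde v$ on $K_j$ and is orthogonal to $V(B_{R_j}\setminus K_j)$. Hence $\widetilde u=T_{K_j}\widetilde v$. From $[u^{B^j}]_{B^j}\leq CM$ we get $\|\widetilde v-U_j\|_{W^{1,2}(B_8)}\leq C\varepsilon_j^{1/2}M$. Since $\ell_j^{1/j}=\varepsilon_j^{1/4}$, estimate \eqref{key-est} yields
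\[
\|u\|_{r,B^j}\geq c_0\,\varepsilon_j^{3/r+1/4}\ell_j^{3/r-1/2}\Big(|\nu_j\cdot U_j|-C\varepsilon_j^{1/4}M\Big).
\]
Suppose that $\Lambda u\neq0$ and $r>6$. Then the last factor stays above a positive constant along a subsequence. On the other hand,
\[
\varepsilon_j^{3/r+1/4}\ell_j^{3/r-1/2}\geq\ell_j^{3/r-1/2+4/j}\to\infty.
\]
This proves \eqref{bad}.

Step 4. Let $u^\circ=\mathcal L_{1/4}e\in C^\infty_{0,\sigma}(B_1)$ and $f=-\Delta u^\circ$. Then $f$ is supported in $\{1/4\leq|x|\leq1/2\}$, so that $f\in C^\infty_{0,\sigma}(\Omega)$. For $u=A^{-1}f$ we have $u^{B_1}=u^\circ$ and $u^\circ(0)=e$. We fix $J$ so large that \eqref{Lambda} implies $\Lambda u\neq0$. This gives item 1. Since $\Omega$ is bounded, the eigenfunctions of $A$ span a dense subspace of $D(A)$. So $\Lambda$ does not vanish on all of them, which gives item 2. For $t>0$, the map $a\mapsto\Lambda e^{-tA}a$ is bounded on $L^2_\sigma(\Omega)$ and is nonzero at such an eigenfunction. Hence it is nonzero at some $a\in C^\infty_{0,\sigma}(\Omega)$, which gives item 3. \qed

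\medskip

The first assertion of Corollary \ref{cor} follows from item 1. For the second, exhaust $\Omega$ by smooth bounded domains $\Omega_m$ containing the support of $f$. The solution $u_m$ in $\Omega_m$ is the orthogonal projection of $u$ onto $V(\Omega_m)$, and so $u_m\to u$ in $L^6$. Since $u$ is unbounded, $\|u_m\|_\infty\to\infty$, whereas $\|\nabla u_m\|_2\|Au_m\|_2\leq C\|f\|_2^2$. \qed

\subsection{Proof of Theorem \ref{thm2}}

We now use one body repeatedly, placing each copy in the fast flow produced by the preceding one. Apply Proposition \ref{key} with $\alpha=1/20$, $R=\infty$ and $\nu=v=U=e$, and put $w^\infty=Q_K\mathcal L_4e$. If $\ell$ is small, then $\|e-w^\infty\|_{\infty,B_3}>3$. Hence there is a ball $E$ with $\overline E\subset B_3\setminus K$ over which the mean of $e-w^\infty$ has modulus greater than $3$.

For $0<\gamma<\infty$, let $w^\gamma$ minimize $\|\nabla w\|_2^2+\gamma\|\dv w\|_2^2$ among the fields $w\in L^6(\R^3)$ with $\nabla w\in L^2$ and $w=e$ on $K$. Since $w^\infty$ is a competitor, every weak limit of $w^\gamma$ as $\gamma\to\infty$ is solenoidal, equals $e$ on $K$ and has no more energy than $w^\infty$. By (F2), it equals $w^\infty$. So there is $\gamma_0$ such that the mean of $e-w^\gamma$ over $E$ has modulus greater than $3$ for all $\gamma\in[\gamma_0,\infty]$. We fix such a $\gamma$.

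Let $f$ and $u^\circ$ be as in Step 4 above. Then $u^\circ$ solves \eqref{lame} in $B_1$. We start from
\[
\Omega_0=B_1,\qquad v_0=u^\circ,\qquad x_0=0,\qquad E_{-1}=B_{1/4}.
\]
Suppose that $v_j$ is the solution to \eqref{lame} in a smooth domain $\Omega_j$, that $E_{j-1}\subset\Omega_j\cap B_{1/4}$ is a ball, and that $x_j\in E_{j-1}$ satisfies $|v_j(x_j)|\geq2^j$. Choose a rotation $\mathcal R$ with $v_j(x_j)=|v_j(x_j)|\mathcal Re$. For small $\varepsilon$ set
\[
K^j=x_j+\varepsilon\mathcal RK,\qquad E_j=x_j+\varepsilon\mathcal RE,\qquad\Omega_{j+1}=\Omega_j\setminus K^j,
\]
and let $v_{j+1}$ be the solution in $\Omega_{j+1}$, extended by zero.

The difference $v_j-v_{j+1}$ has the least energy among the admissible fields in $\Omega_j$ which equal $v_j$ on $K^j$. Note that $v_j$ is smooth near $x_j$. We compare with $\mathcal L_{4\varepsilon}v_j$ centered at $x_j$, or with a plain cut-off of $v_j$ if $\gamma<\infty$, to get
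\begin{equation}
\|\nabla(v_j-v_{j+1})\|_2=O(\varepsilon^{1/2}).
\label{small}
\end{equation}
Thus the rescaled fields $\mathcal R^{-1}(v_j-v_{j+1})(x_j+\varepsilon\mathcal Ry)$ are bounded in $L^6(\R^3)$, and their gradients are bounded in $L^2(\R^3)$. Any weak limit as $\varepsilon\to0$ equals $|v_j(x_j)|e$ on $K$ and solves the homogeneous system outside $K$. So it is $|v_j(x_j)|w^\gamma$. We can therefore fix $\varepsilon=\varepsilon_j$ so small that
\begin{enumerate}
\item $B_{16\varepsilon_j}(x_j)\subset E_{j-1}$;
\item the mean of $v_{j+1}$ over $E_j$ has modulus at least $2^{j+1}$;
\item $\|\nabla(v_j-v_{j+1})\|_2\leq2^{-j}|E_{j-1}|^{1/6}$.
\end{enumerate}
By item 2 there is $x_{j+1}\in E_j$ with $|v_{j+1}(x_{j+1})|\geq2^{j+1}$, and the induction continues.

The balls $E_j$ shrink to a point $x_*$. We set $\Omega=B_1\setminus(\{x_*\}\cup\bigcup_jK^j)$. The point $x_*$ and all $K^i$ with $i\geq j$ lie in $B_{3\varepsilon_j}(x_j)$. By item 1, $\Omega$ contains the shell $\{6\varepsilon_j\leq|x-x_*|\leq12\varepsilon_j\}$, and so it is of class $\mathcal S$. Since $K^j\subset B_{6\varepsilon_j}(x_*)$ has capacity $\varepsilon_j\operatorname{cap}K$, each of the disjoint intervals $(6\varepsilon_j,12\varepsilon_j)$ contributes at least $\operatorname{cap}K/12$ to the integral in \eqref{wiener}. Hence that integral diverges.

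By item 3, the sequence $v_j$ converges in $W^{1,2}_0(B_1)$ to a field $v$ which vanishes on every $K^j$. By Lemma \ref{density}, $v$ is the weak solution to \eqref{lame} in $\Omega$. Item 3 also gives $\|v-v_{j+1}\|_6\leq C|E_j|^{1/6}$. So the mean of $v$ over $E_j$ has modulus at least $2^{j+1}-C$, and $v$ is unbounded near $x_*$. \qed

\subsection{Proof of Theorem \ref{thm3}}

The energy relation gives $\|e^{-tA}\mathbb Pf\|_2\leq\|f\|_2$ and $\|\nabla e^{-tA}\mathbb Pf\|_2\leq t^{-1/2}\|f\|_2$. With the Sobolev inequality, this yields \eqref{LqLr} for $q=2\leq r\leq6$. Since $e^{-tA}\mathbb P$ is symmetric, the set of valid pairs is invariant under $(q,r)\mapsto(r',q')$, where the prime denotes the conjugate exponent. The semigroup property then gives the sufficiency.

By the same invariance, it remains to show that $r\leq6$ and $q\leq2$ are necessary. The first follows from item 3 of Theorem \ref{thm1}. For the second we use a long pipe with one constriction. Given $L\geq1$, define $\varrho>0$ by
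\[
\varrho(s)^{-2}=\frac1{1+s^2}+\frac L{L^2+s^2}.
\]
Then, uniformly in $L$,
\[
\varrho\geq2^{-1/2},\qquad|\varrho'|+|\varrho\varrho''|\leq C,\qquad\int_\R\varrho^{-2}\,ds=2\pi.
\]
Also $\varrho^2\leq2L$ for $|s|\leq L$, and $\varrho^2\leq2$ for $|s|\leq1$. Let $\Omega$ be the complement in $\R^3$ of the surface $\{|x'|=\varrho(x_3),\ |x_3|\leq L\}$. For $u\in L^2_\sigma(\Omega)$, the flux through the cross section $\{|x'|<\varrho(x_3)\}$ has the same value $\eta(u)$ for almost every $x_3\in(-L,L)$. Averaging over $0<x_3<1$, we get $|\eta(u)|\leq C\|u\|_r$. Averaging over $L/2<x_3<L$, we get $\eta(u)=\langle f,u\rangle$, where $f$ equals $2e/L$ in that part of the pipe and is zero elsewhere. Note that $\|f\|_q\leq CL^{2/q-1}$.

Take $\zeta\in C_0^\infty(\R^2)$, supported in the disc of radius $1/2$ and with integral one. With $\varrho=\varrho(x_3)$, set
\[
\psi(x)=\varrho^{-2}\zeta(x'/\varrho)\,\big(\varrho'x'/\varrho,\ 1\big).
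\]
This field is solenoidal and vanishes near $\partial\Omega$, and $\eta(\psi)=1$. From $|\psi|\leq C\varrho^{-2}$ and $|\nabla\psi|\leq C\varrho^{-3}$ we get $\|\psi\|_{W^{1,2}}\leq C$. The lifts $\mathcal L_s\psi$ converge to $\psi$ in $W^{1,2}$ as $s\to\infty$, so that $\psi\in D(A^{1/2})$. Hence $\|e^{-tA/2}\psi-\psi\|_2\leq Ct^{1/2}$. Since $\|f\|_2\leq C$, there is $t>0$, independent of $L$, for which
\[
\langle e^{-tA/2}\mathbb Pf,\psi\rangle=\langle f,e^{-tA/2}\psi\rangle\geq1/2.
\]
For this $t$ we obtain
\[
C\|e^{-tA}\mathbb Pf\|_r\geq\eta(e^{-tA}\mathbb Pf)=\|e^{-tA/2}\mathbb Pf\|_2^2\geq\frac1{4\|\psi\|_2^2}\geq c.
\]
If $q>2$, then $\|f\|_q\to0$ as $L\to\infty$, which contradicts \eqref{LqLr}. \qed

\end{document}
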